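\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\les}{\lesssim}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jp}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[A log--log barrier for nonlocal collapse]{A log--log barrier for mass-critical collapse with nonlocal and gauge interactions}
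\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hartree equation, Davey--Stewartson system, Chern--Simons--Schr\"odinger system, blow-up rate, self-similar}
\subjclass[2020]{35B44, 35Q55, 35Q35}

\begin{abstract}
We study the speed of collapse for three mass-critical Schr\"odinger models with nonlocal self-interaction: the Hartree equation, the elliptic--elliptic Davey--Stewartson system, and the Chern--Simons--Schr\"odinger system. For every finite-time blow-up solution, of any mass and with no symmetry, we exclude the self-similar rate and show that the gradient reaches the log--log rate along a sequence of times. Both statements follow from a bound on the duration of a self-similar collapse, whose proof uses only the local conservation laws of mass and momentum.
\end{abstract}
\maketitle

\section{Introduction}
We study the Schr\"odinger equation with a nonlocal cubic interaction on $\R^d$, $d\ge2$:
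\begin{equation}\label{eq:NL}\tag{NL}
iu_t+\Delta u+V[|u|^2]u=0,\qquad \widehat{V[f]}=\sigma\widehat f.
\end{equation}
The symbol $\sigma$ is real, even, smooth on $\R^d\setminus\{0\}$, and homogeneous of degree $2-d$. Two cases are of particular interest.
\begin{itemize}
\item For $d\ge3$ and $V[f]=|x|^{-2}*f$, \eqref{eq:NL} is the mass-critical \emph{Hartree equation}. In dimension four this is the gravitational Schr\"odinger--Poisson system.
\item For $d=2$ and $\sigma=c_1+c_2\xi_1^2/(\xi_1^2+c_3\xi_2^2)$ with $c_3>0$, \eqref{eq:NL} is the elliptic--elliptic \emph{Davey--Stewartson system} of gravity--capillary waves.
\end{itemize}
We treat in parallel the \emph{Chern--Simons--Schr\"odinger system} on $\R^2$, in the Coulomb gauge and with any coupling $g\in\R$:
\begin{equation}\label{eq:CSS}\tag{CSS}
\begin{cases}
iD_0u+D_1^2u+D_2^2u+g|u|^2u=0,\\
F_{01}=-\im(\bar uD_2u),\quad F_{02}=\im(\bar uD_1u),\quad F_{12}=-\tfrac12|u|^2.
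\end{cases}
\end{equation}
Here $\pa_0=\pa_t$, $D_\mu=\pa_\mu+iA_\mu$, and $F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu$. For \eqref{eq:CSS} we set $\sigma=g$.

These equations conserve the mass $M=\norm u_{L^2}^2$ and admit the scaling $u\mapsto\la^{d/2}u(\la^2t,\la x)$, which preserves $M$. In the focusing cases, virial arguments produce solutions that blow up at a finite time $T$ \cite{Caz,GS,BBS}. The local theory and scaling force such a solution to satisfy
\begin{equation}\label{eq:scaling}
\norm{\na u(t)}_{L^2}\ge\frac{c(M)}{\sqrt{T-t}}.
\end{equation}
The question is whether this \emph{self-similar rate} can be attained and, if not, by how much it must be exceeded.

For the local nonlinearity $|u|^{4/d}u$, much is known. The correction $\sqrt{\log|\log(T-t)|}$ to \eqref{eq:scaling} was predicted in \cite{Fra,LPSS} and first realized by Perelman \cite{Per}. Merle and Rapha\"el \cite{MR04,MR05,MR06} established the log--log law for masses slightly above that of the ground state, under a spectral property verified in low dimensions \cite{FMR}. Kwak and Kwon \cite{KK} recently removed the restriction on the mass. They exclude the self-similar rate for all solutions, and prove a sharp time-averaged log--log bound for radial solutions in dimensions $d\ge2$.

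For nonlocal interactions, the same law has been predicted by asymptotic and numerical methods. This is due to Papanicolaou, Sulem, Sulem, and Wang \cite{PSSW} for the Davey--Stewartson system, and to Yang, Roudenko, and Zhao \cite[Conjecture~1]{YRZ} for equations of Hartree type. Particular solutions of the Hartree equation with faster rates are constructed in \cite{KLR,GSW}. We know of no improvement of \eqref{eq:scaling} that holds for all blow-up solutions of either equation, even near the ground state. For \eqref{eq:CSS}, a stronger bound is due to Kim, Kwon, and Oh \cite{KKO} for equivariant solutions of the self-dual system, and we know of none without symmetry.

The answer is not evident from the classical limit. Point masses attracting through the potential $|x|^{-2}$ do collapse at the scale $\sqrt{T-t}$. Moreover, the interaction is felt far from the mass that generates it, and without symmetry that mass may form several moving bubbles.

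Our main result answers the question for all three models.

\begin{thm}[Log--log barrier]\label{thm:main}
Let $u$ be an $H^1$ solution of \eqref{eq:NL} or an $H^2$ solution of \eqref{eq:CSS}. Assume that $u$ has mass $M$ and blows up at time $T<\infty$. There are $c=c(d,\sigma,M)>0$ and $t_*<T$ such that, whenever $t_*\le t_0<t_1<T$ and $T-t_0\ge e(T-t_1)$,
\begin{equation}\label{eq:main}
\max_{t_0\le t\le t_1}(T-t)\norm{\na u(t)}_{L^2}^2\ge c\log\log\frac{T-t_0}{T-t_1}.
\end{equation}
\end{thm}

\begin{cor}[Exclusion of the self-similar rate]\label{cor:main}
Under the same assumptions, $\sqrt{T-t}\,\norm{\na u(t)}_{L^2}$ is unbounded as $t\to T$. More precisely,
\[
\limsup_{t\to T}\sqrt{\frac{T-t}{\log|\log(T-t)|}}\,\norm{\na u(t)}_{L^2}\ge\sqrt c.
\]
\end{cor}

\begin{rem}
The double logarithm cannot be improved within the class \eqref{eq:NL}. Indeed, $d=2$ and $\sigma=1$ give the cubic equation, which has log--log solutions \cite{MR06,FMR}. We do not construct such solutions for nonconstant $\sigma$, so the stable-dynamics part of the predictions in \cite{PSSW,YRZ} is not addressed. Note also that \eqref{eq:main} bounds the maximum over every time window. We do not claim a log--log bound at each individual time.
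\end{rem}

Theorem~\ref{thm:main} comes from a statement about a fluid. Let $w\ge0$ be an amplitude and $p$ a vector field, and write
\[
\rho=w^2,\qquad S=p\otimes p+4\na w\otimes\na w.
\]
For $h\ge0$, consider the system of quantum hydrodynamics
\begin{equation}\label{eq:Q}\tag{Q$_h$}
\begin{cases}
\pa_t\rho+\dv(wp)=0,\\
\pa_t(wp)+\dv S-\na\Delta\rho=\rho\F,\qquad \F=2\na V[\rho]+\tfrac{h^2}4x.
\end{cases}
\end{equation}
A \emph{solution} on a compact interval $I$ is a distributional solution with $w\in C(I;L^2)\cap L^\infty(I;H^1)$ and $p\in L^\infty(I;L^2_{\rm loc})$. Both \eqref{eq:NL} and \eqref{eq:CSS} give solutions of (Q$_0$) with $w=|u|$. Their kinetic energy is
\[
G(t)=\norm{\na w(t)}_{L^2}^2+\tfrac14\norm{p(t)}_{L^2}^2.
\]

\begin{thm}[Duration of a self-similar collapse]\label{thm:fluid}
Let $t_0<t_1<T$ and $K\ge1$. Let $(w,p)$ be a solution of $(\mathrm Q_0)$ on $[t_0,t_1]$ of mass $\int\rho=M$. Assume that $G(t)\le K/(T-t)$ for almost every $t$, and that for some $x_0\in\R^d$,
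\begin{equation}\label{eq:conc}
\int_{|x-x_0|\le\sqrt{K(T-t_1)}}\rho(t_1,x)\,dx\ge\frac1K.
\end{equation}
Then, with $C=C(d,\sigma,M)$,
\[
\log\frac{T-t_0}{T-t_1}\le e^{CK}.
\]
\end{thm}

No sign condition on $\sigma$, irrotationality, or Strichartz estimate enters Theorem~\ref{thm:fluid}. This is why it covers the gauge field in \eqref{eq:CSS}.

We use two devices of Kwak and Kwon \cite[Section~3.2]{KK}. The first is the lens transform, which turns a self-similar collapse into a state held at the top of a repulsive harmonic potential. The second is the time-averaged virial identity, in which the kinetic and fourth-order terms combine into the second derivative of a logarithm. Identity \eqref{eq:hardy} below is the multiplier form of their Cauchy--Schwarz step, and the slope of our weight is brought down by the repulsive force as in their differential inequality.

Two further steps deal with moving bubbles and the long-range force. We place a planar weight at the outermost point of spacetime that carries polynomially small mass. Its time scale grows with the distance from that point, so that a bounded slope suffices. We then bound the self-interaction in the tail by a localized form of the interaction Morawetz estimate \cite{CKSTT,CGT,PV}.

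\section{Preliminaries}
\subsection{Notations}
We write $X\les Y$ if $X\le CY$, where $C$ depends only on $d$, $\sigma$, and the relevant mass bound ($M$, or $M_0$ in Sections~\ref{sec:local} and~\ref{sec:tunnel}). We set $\jp z=(1+z^2)^{1/2}$ and $z_+=\max\{z,0\}$, and $B(y,r)$ is an open ball. For $0\le\theta<1$, define $q_\theta$ by
\[
\frac1{q_\theta}=\frac12-\frac\theta d,
\]
so that $H^1\subset L^{q_\theta}$. Bounds involving $p$ are understood for almost every time.

\subsection{The interaction}
The operator $V$ is the convolution with an even distribution $k$, homogeneous of degree $-2$ and smooth away from the origin. By the Hardy--Littlewood--Sobolev inequality if $d\ge3$, and the Calder\'on--Zygmund inequality if $d=2$,
\begin{equation}\label{eq:HLS}
\norm{V[f]}_{L^{\tilde r}}\les_r\norm f_{L^r},\qquad\frac1{\tilde r}=\frac1r-1+\frac2d,\quad1<r\le\tilde r<\infty.
\end{equation}
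Apply this to $\na\rho=2w\na w$, and interpolate $L^{q_{2/3}}$ between $L^2$ and $L^{q_{3/4}}$. For every measurable set $U$ we obtain
\begin{equation}\label{eq:force}
\int_U\rho|\na V[\rho]|\les\norm w_{L^{q_{2/3}}(U)}^2\norm w_{H^1}^2,\qquad
\norm w_{L^{q_{2/3}}(U)}\les\norm w_{L^2(U)}^{1/9}\norm w_{H^1}^{8/9}.
\end{equation}
In particular, the right-hand side of \eqref{eq:Q} is locally integrable. We measure the interaction by
\[
\E(f)=\int_{\R^d}|\xi|^{2-d}|\widehat f(\xi)|^2d\xi.
\]
The Sobolev and Gagliardo--Nirenberg inequalities give, for real $v\in H^1$,
\begin{equation}\label{eq:GN}
\Big|\int v^2V[v^2]\Big|\les\E(v^2)\les\norm v_{L^{q_{1/2}}}^4\les\norm v_{L^2}^2\norm{\na v}_{L^2}^2.
\end{equation}
The next lemma is the usual symmetrization of the force.

\begin{lem}\label{lem:comm}
Let $f=v^2$ with $v\in H^1$ real. Let $Y$ be a smooth vector field supported in a ball of radius $r$. Then
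\[
\Big|\int f\,Y\cdot\na V[f]\Big|\les\big(\norm{\na Y}_{L^\infty}+r^2\norm{\na^3Y}_{L^\infty}\big)\E(f).
\]
\end{lem}
\begin{proof}
Both sides are continuous in $v\in H^1$, so we may take $v\in C_c^\infty$. Since $\na V$ is antisymmetric, the integral equals $\frac12\sum_j\langle f,[Y_j,\pa_jV]f\rangle$. For $d\ge3$ this is
\[
\frac12\iint(Y(y)-Y(y'))\cdot\na k(y-y')f(y)f(y')\,dy\,dy'.
\]
As $f\ge0$, it is bounded by a constant times
\[
\norm{\na Y}_{L^\infty}\iint|y-y'|^{-2}f(y)f(y')\,dy\,dy'\les\norm{\na Y}_{L^\infty}\E(f).
\]
For $d=2$, the function $\xi\sigma(\xi)$ is Lipschitz. The Fourier kernel of the commutator is therefore $O(|\xi-\xi'||\widehat Y(\xi-\xi')|)$, and Young's inequality gives the bound $\norm{\widehat{\na Y}}_{L^1}\norm f_{L^2}^2$. We conclude with $\norm{\widehat{\na Y}}_{L^1}\les r^{-1}\norm{\na Y}_{L^2}+r\norm{\na^3Y}_{L^2}$.
\end{proof}

\subsection{Local theory and conservation laws}
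We put $D=\na$ for \eqref{eq:NL} and $D=(D_1,D_2)$ for \eqref{eq:CSS}. The following is known. For \eqref{eq:NL}, see \cite[Sections~3.3 and~4.3]{Caz} and \cite{GS}; by \eqref{eq:HLS}, the nonlinearity is locally Lipschitz from $L^{q_{1/2}}$ to its dual. For \eqref{eq:CSS}, see \cite{BBS,Lim}.

\begin{prop}\label{prop:lwp}
Data in $H^1$ for \eqref{eq:NL}, or in $H^2$ for \eqref{eq:CSS}, generate a unique maximal solution, continuous in time with values in the same space. The mass and the energy
\[
E=\frac12\norm{Du}_{L^2}^2-\frac14\int|u|^2V[|u|^2]
\]
are conserved. The lifespan is bounded below uniformly for data in a bounded subset of $H^1$.
\end{prop}

Rescaling $u(t)$ so that its gradient has norm one yields \eqref{eq:scaling}. In the Coulomb gauge,
\[
\norm{A_ju}_{L^2}\les\norm{|u|^2}_{L^{4/3}}\norm u_{L^4}\les\norm{\na|u|}_{L^2},\qquad j=1,2.
\]
Since $|\na|u||\le\min\{|\na u|,|Du|\}$, the norms $\norm{\na u}_{L^2}$ and $\norm{Du}_{L^2}$ are comparable.

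We use the hydrodynamic variables of Antonelli and Marcati \cite{AM}:
\[
w=|u|,\qquad p=2\im(\bar uDu)/|u|,
\]
with $p=0$ where $u=0$.

\begin{lem}\label{lem:madelung}
On compact subintervals of the lifespan, $(w,p)$ solves $(\mathrm Q_0)$, and $G=\norm{Du}_{L^2}^2$.
\end{lem}
\begin{proof}
We have $Du=0$ almost everywhere on $\{u=0\}$, and $\bar uDu/|u|=\na w+\frac i2p$ elsewhere. Hence $S_{jl}=4\re(D_ju\overline{D_lu})$ and $G=\norm{Du}_{L^2}^2$. For \eqref{eq:NL}, the two equations are the standard local laws for $|u|^2$ and $2\im(\bar u\na u)$. They hold for $H^1$ solutions by mollification, because $V[|u|^2]u\in C_tL^2$ by \eqref{eq:HLS}.

For \eqref{eq:CSS}, perform the same computation with covariant derivatives. The commutators $[D_\mu,D_\nu]=iF_{\mu\nu}$ add the Lorentz force
\[
2F_{0j}|u|^2-4\sum_lF_{jl}\im(\bar uD_lu)
\]
to the $j$-th momentum equation. This force vanishes identically by the second line of \eqref{eq:CSS}.
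\end{proof}

Eliminating $\pa_t(wp)$ from \eqref{eq:Q} gives the virial identity. For every test function $\alpha$ compactly supported in spacetime,
\begin{equation}\label{eq:virial}
\iint\Big(\na^2\alpha:S-\rho\,\Delta^2\alpha+\rho\,\na\alpha\cdot\F-\rho\,\pa_t^2\alpha\Big)=0.
\end{equation}

\subsection{The lens transform}
\begin{lem}\label{lem:lens}
Let $(w,p)$ solve $(\mathrm Q_0)$ for $t<T$, and let $h>0$. Set $\la=\sqrt{h(T-t)}$, $y=x/\la$, and $ds=dt/\la^2$. Then
\[
\tilde w(s,y)=\la^{d/2}w(t,x),\qquad\tilde p(s,y)=\la^{d/2+1}p(t,x)+\tfrac h2y\tilde w(s,y)
\]
solve \eqref{eq:Q} in the variables $(s,y)$.
\end{lem}
\begin{proof}
We have $\pa_s\log\la=-h/2$ and $V[\tilde\rho]=\la^2V[\rho]$. Put $J=\la^{d+1}wp$ and $\tilde J=\tilde w\tilde p=J+\frac h2y\tilde\rho$. The chain rule gives $\pa_s\tilde\rho=-\dv\tilde J$ and
\begin{align*}
\pa_s\tilde J_j={}&-\sum_l\pa_l\Big(\la^{d+2}S_{jl}+\frac h2(y_lJ_j+y_j\tilde J_l)\Big)\\
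&+\pa_j\Delta\tilde\rho+2\tilde\rho\,\pa_jV[\tilde\rho]+\frac h2(\tilde J_j-J_j).
\end{align*}
The expression in parentheses is $\tilde S_{jl}$, and the last term is $\frac{h^2}4y_j\tilde\rho$.
\end{proof}

\section{Local control of the self-interaction}\label{sec:local}
In this section and the next, the variables are $(s,y)$ and we fix $N=90d$. The following class describes a collapse that has released almost no mass over a long range of scales.

\begin{defn}\label{def:trapped}
Let $M_0\ge1$, $0<h<1$, and $\La\ge e^{1/h}$. A solution of \eqref{eq:Q} on $|s|\le2h^{-N}$ is \emph{trapped} if, on this interval,
\begin{gather}
\norm{w(s)}_{H^1}+\norm{p(s)-\tfrac h2yw(s)}_{L^2}\le M_0,\label{eq:H1}\\
\norm{w(s)}_{L^2(R\le|y|\le4\La)}\le\frac{M_0}{hR}\qquad\text{for }0<R\le\La.\label{eq:tail}
\end{gather}
\end{defn}

Let $|y_0|\le2\La$. Use \eqref{eq:tail} with $R=|y_0|/2$ if $|y_0|\ge4$, and \eqref{eq:H1} otherwise. Together with \eqref{eq:force}, this shows that a trapped solution satisfies
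\begin{equation}\label{eq:local}
\norm{hyw}_{L^2(B(y_0,2))}+\norm p_{L^2(B(y_0,2))}+\norm{\rho\F}_{L^1(B(y_0,2))}\les1.
\end{equation}

By \eqref{eq:GN}, the interaction energy in a ball is at most linear in the mass of that ball. We need a superlinear bound, which holds after integration in time.

\begin{lem}[Local Morawetz estimate]\label{lem:morawetz}
Let $(w,p)$ be trapped, $|y_0|\le2\La$, and $0<r\le1/3$. Let $\zeta\in C_c^\infty(B(y_0,3r))$ satisfy $0\le\zeta\le1$ and $|\na^j\zeta|\les r^{-j}$ for $j=1,2$. Let $I$ be an interval of length one whose $1$-neighborhood $I^*$ lies in $\{|s|\le2h^{-N}\}$. Put
\[
m(s)=\int_{B(y_0,3r)}\rho(s),\qquad\mu=\sup_Im.
\]
Then
\begin{equation}\label{eq:morawetz}
\int_I\E(\zeta^2\rho)\,ds\les r^{-3/4}\mu^{1/30}\int_{I^*}m\,ds.
\end{equation}
\end{lem}
\begin{proof}
Write $f=\zeta^2\rho$ and $J=\zeta^2wp$. H\"older's inequality and $H^1\subset L^{q_{3/4}}$ give $m\les r^{3/2}$, so that $\norm{\na(\zeta w)}_{L^2}^2\les r^{-1/2}$. By \eqref{eq:GN},
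\begin{equation}\label{eq:first}
\E(f)\les r^{-1/2}m.
\end{equation}
We claim that also
\begin{equation}\label{eq:second}
\int_I\int|\xi|^{3-d}|\widehat f|^2\,d\xi\,ds\les r^{-3}\int_{I^*}m\,ds.
\end{equation}

Let $\ell$ be the convolution of $|y|$ with a centered Gaussian of integral one and small width. It is smooth, even, and convex. Set $Z=\na\ell*f$. Integration by parts with $\dv(y/|y|)=(d-1)/|y|$ gives
\[
\sup_y\int|y-y'|^{-1}f(y')\,dy'\les\norm{\zeta w}_{L^2}\norm{\na(\zeta w)}_{L^2}.
\]
Thus, uniformly in the width of the Gaussian,
\begin{equation}\label{eq:Z}
|Z|\le m,\qquad|\na Z|\les r^{-1}m^{1/2}.
\end{equation}
By the continuity equation, $Z$ and its spatial derivatives are Lipschitz in $s$, and
\[
\pa_sZ=-\na^2\ell*J+\na\ell*(wp\cdot\na\zeta^2).
\]
Take $0\le\vartheta\in C_c^\infty(I^*)$ with $\vartheta=1$ on $I$ and $|\vartheta'|\les1$. Testing the momentum equation with $\vartheta\zeta^2Z$, we get
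\begin{equation}\label{eq:test}
\iint\vartheta'Z\cdot J+\vartheta\Big(\pa_sZ\cdot J+\na(\zeta^2Z):S+\na\dv(\zeta^2Z)\cdot\na\rho+fZ\cdot\F\Big)=0.
\end{equation}

On $B(y_0,3r)$, the $L^1$ norms of $wp$ and $\na\rho$ are $O(m^{1/2})$, and those of $S$ and $\rho\F$ are $O(1)$, by \eqref{eq:H1} and \eqref{eq:local}. Hence, by \eqref{eq:Z}, the terms of \eqref{eq:test} containing $\vartheta'$, $\F$, or a derivative of $\zeta$ have spatial integral $O(r^{-3}m)$. Furthermore,
\[
\int\zeta^2\na\dv Z\cdot\na\rho=\int\na\dv Z\cdot\na f+\int\dv Z\,\dv(\rho\na\zeta^2),
\]
and the last integral is again $O(r^{-3}m)$. What remains is
\[
\int\zeta^2\na Z:S-\int J\cdot(\na^2\ell*J)+\int\na(\Delta\ell*f)\cdot\na f.
\]
Since $\na Z\ge0$ and $S\ge p\otimes p$, the first two terms together are at least
\[
\frac12\iint\zeta(y)^2\zeta(y')^2\,X\cdot\na^2\ell(y-y')X\,dy\,dy'\ge0,\qquad X=w(y')p(y)-w(y)p(y').
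\]
As the width of the Gaussian tends to zero, the third term increases to a positive multiple of $\int|\xi|^{3-d}|\widehat f|^2$. This proves \eqref{eq:second}.

We may assume $\mu>0$. Split the integral defining $\E(f)$ at $|\xi|=\mu^{-1/3}$. We use $|\widehat f|\les m$ on the low frequencies and \eqref{eq:second} on the high frequencies, and find
\begin{equation}\label{eq:third}
\int_I\E(f)\,ds\les r^{-3}\mu^{1/3}\int_{I^*}m\,ds.
\end{equation}
The geometric mean of \eqref{eq:first} and \eqref{eq:third}, with weights $9/10$ and $1/10$, is \eqref{eq:morawetz}.
\end{proof}

\section{Tunneling through the repulsive potential}\label{sec:tunnel}
We now show that a trapped solution is almost empty as soon as $\La$ is exponentially large in $1/h$.

\begin{prop}\label{prop:tunnel}
For every $M_0\ge1$ there are $C_0\ge1$ and $h_0>0$ with the following property. If $h\le h_0$ and $(w,p)$ is trapped with $\La=e^{C_0/h}$, then
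\begin{equation}\label{eq:empty}
\int_0^1\int_{|y|\le h^{-2}}\rho\,dy\,ds\le4h^{N-2}.
\end{equation}
\end{prop}

The proof occupies this section. It involves a large constant $L=L(d,\sigma,M_0)\ge100\sqrt d$, fixed at the end. We set $C_0=5000L^2$ and then take $h$ small in terms of $L$ and $M_0$; in particular $h\le L^{-2}$. Implicit constants do not depend on $L$ or $h$. Suppose that \eqref{eq:empty} fails.

\subsection{Choice of a base point}
For integers $|n|\le h^{-N}$ and $j\ge0$, let
\[
m_{n,j}=\int_n^{n+1}\int_{\{j\le|y_1|<j+1,\ |y|\le\La\}}\rho\,dy\,ds.
\]
Then $m_{0,j}\ge2h^N$ for some $j$. Choose $(n_*,j_*)$ maximizing
\[
(m_{n,j}-h^N)\exp(j-h^4|n|),
\]
and write $m_*=m_{n_*,j_*}$. The maximum is at least $h^N$, so $h^N<m_*\le M_0^2$. By \eqref{eq:tail}, $j_*\le M_0h^{-1-N/2}$. Consequently
\[
h^4|n_*|\le j_*+\log(M_0^2h^{-N}),
\]
and $|n_*|\le h^{-6-N/2}$. We translate time so that $n_*=0$. Maximality then gives
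\begin{equation}\label{eq:envelope}
m_{n,j}\le h^N+m_*e^{1+j_*-j},\qquad|n|\le h^{-4},\quad j\ge0.
\end{equation}

The system is invariant under $(w,p)(y)\mapsto(w,-p)(-y)$, since $\sigma$ is even. We may therefore assume that at least half of $m_*$ comes from $y_1\ge0$. From now on we write
\[
z=y_1-j_*,\qquad\omega(z)=\jp{z_+}^{-2}+h^2.
\]

\begin{lem}\label{lem:ball}
For $|s|\le2h^{-3}$ and $|y|\le2\La$,
\begin{equation}\label{eq:ball}
\mu(s,y)\coloneqq\int_{B(y,1)}\rho(s)\les(e^{-z_+}+h^N)^{2/3}.
\end{equation}
In particular, $\mu(s,y)^{1/30}\les\omega(z)$.
\end{lem}
\begin{proof}
Let $0\le\zeta\le1$ be a standard cutoff, equal to one on $B(y,1)$ and supported in $B(y,2)$. By the continuity equation and \eqref{eq:local}, the bounded function $\nu(s)=\norm{\zeta w(s)}_{L^2}$ is Lipschitz with constant $O(1)$. Thus $\nu(s)^3\les\int_n^{n+1}\nu^2$ for $s\in[n,n+1]$.

If $z\le0$ there is nothing to prove. Otherwise $B(y,2)$ meets at most five of the slabs, each with $j\ge y_1-3$. Its part outside $\{|y|\le\La\}$ has mass at most $M_0^2(h\La)^{-2}\le h^N$. Now \eqref{eq:envelope} yields \eqref{eq:ball}. The last assertion follows from $N/45\ge2$.
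\end{proof}

\subsection{The weight}
Set $z_0=80L/h$. Take a smooth function $\eta$ with $0\le\eta'\le h$, such that $\eta=0$ for $z\le z_0$ and $\eta=6L$ for $z\ge z_0+7L/h$. Define $\phi$ and $\psi$ by
\begin{gather*}
\phi(0)=0,\qquad\phi'(z)=L(3+\arctan z)-\eta(z),\\
\psi(s,z)=\phi(z)-\log(1+z^2+s^2)-\log\cosh(hs/8).
\end{gather*}
Our multiplier $a$ and its derivative $b$ are
\[
b(s,z)=\int_{-\infty}^ze^{\psi(s,z')}dz',\qquad a(s,z)=\int_{-\infty}^zb(s,z')\,dz'.
\]
Direct differentiation gives
\begin{gather}
|\psi_z|\le5L,\qquad\psi_z\ge L\ \text{ for }z\le z_0,\qquad|\psi_{zz}|\le2L,\label{eq:psi1}\\
\psi_{zz}\ge(L-2)\jp z^{-2}-\eta',\label{eq:psi2}\\
|\psi_s|+|\psi_{ss}|\les1,\qquad\psi_{ss}+\psi_s^2\le4\jp z^{-2}+h^2/32.\label{eq:psi3}
\end{gather}
Integrating \eqref{eq:psi1}, we obtain
\begin{equation}\label{eq:b}
e^\psi\le5Lb\ \text{ everywhere},\qquad L^2a\le Lb\le e^\psi\ \text{ for }z\le z_0.
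\end{equation}
Since $b$ increases in $z$, we also have $a\le zb$ for $z\ge z_0$. Moreover,
\begin{equation}\label{eq:breg}
|\pa_z^jb|\les L^jb\quad(j\le3),\qquad|b_s|\les b,\qquad|a_s|+|a_{ss}|\les a.
\end{equation}
Finally, $\phi$ decreases for $z\ge z_0+7L/h$, so $\phi\le435L^2/h$ and
\begin{equation}\label{eq:bmax}
b(s,z)\le\beta e^{-h|s|/8},\qquad\beta\coloneqq e^{500L^2/h}.
\end{equation}

In the absence of self-interaction, the coefficient of $\rho$ in the virial inequality will be
\[
\PP=\psi_{zz}e^\psi+\tfrac{h^2}4y_1b-a_{ss}.
\]

\begin{lem}\label{lem:positive}
We have $\PP\ge\frac1{28}L^2\omega b-L^2|z|\,b\,\mathbf1_{\{z\le-2\}}$.
\end{lem}
\begin{proof}
Note that $y_1\ge z$. By \eqref{eq:psi3},
\begin{equation}\label{eq:ass}
a_{ss}\le\frac{h^2}{32}a+4\int_{-\infty}^z(z-z')\jp{z'}^{-2}e^{\psi(s,z')}dz'.
\end{equation}
On $\{z\le z_0\}$, the logarithm of $\jp z^{-2}e^\psi$ has slope at least $L-1$.

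Suppose first that $z\le z_0$. The integral in \eqref{eq:ass} is at most $(L-1)^{-2}\jp z^{-2}e^\psi$, so $a_{ss}\le(h^2+\jp z^{-2})b$ by \eqref{eq:b}. Using \eqref{eq:psi2} and \eqref{eq:b} again,
\begin{equation}\label{eq:Pin}
\PP/b\ge\tfrac12L^2\jp z^{-2}+\tfrac{h^2}4(z-4).
\end{equation}
For $z\le-2$, the right-hand side is at least $-|z|$, and $\omega\le2$; the claim follows. For $-2\le z\le1/h$, we have $h^2\le2\jp z^{-2}$ and $\omega\le7\jp z^{-2}$. Then \eqref{eq:Pin} gives $\PP/b\ge\frac14L^2\jp z^{-2}\ge\frac1{28}L^2\omega$. For $1/h\le z\le z_0$, it gives $\PP/b\ge h^2z/8$.

Suppose next that $z\ge z_0$. In the integral in \eqref{eq:ass}, the range $z'\ge z_0$ contributes at most $z_0^{-2}zb$. The range $z'\le z_0$ contributes at most
\[
z_0^{-2}e^{\psi(s,z_0)}\frac z{L-1}\le6z_0^{-2}zb.
\]
Hence $a_{ss}\le\frac{h^2}{16}zb$. Also $\psi_{zz}e^\psi\ge-5Lhb\ge-\frac{h^2}{16}zb$, by the choice of $z_0$. Therefore $\PP/b\ge h^2z/8$ here as well.

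It remains to note that for $z\ge1/h$, we have $h^2z/8\ge h/8\ge L^2h^2/8\ge L^2\omega/16$.
\end{proof}

\subsection{The virial inequality}
Let $\Omega=\{|s|\le h^{-3},\ |y|\le\La\}$. Take a cutoff $\chi(s,y)=\chi_0(h^3s)\chi_0(|y|/\La)$, where $0\le\chi_0\le1$ is smooth, equals one on $[-1,1]$, and is supported in $(-2,2)$. We apply \eqref{eq:virial} to $\alpha=\chi a$.

\begin{lem}\label{lem:virial}
We have
\begin{equation}\label{eq:virineq}
\iint_\Omega\PP\rho\les L^{7/4}\iint_\Omega\omega b\rho+e^{-1/h}.
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1: the border.} The cutoff errors will be supported in $\Gamma_1\cup\Gamma_2$, where
\begin{align*}
\Gamma_1&=\{\tfrac12h^{-3}\le|s|\le2h^{-3},\ |y|\le2\La\},\\
\Gamma_2&=\{|s|\le2h^{-3},\ \tfrac12\La\le|y|\le2\La\}.
\end{align*}
On the support of $\chi$ we have $a\les\La b$. On $\Gamma_1$, \eqref{eq:breg} and \eqref{eq:bmax} show that $a$ and all its derivatives used below are at most $e^{-h^{-2}/20}$. The integrals of $|S|$ and $\rho(1+|y|+|\F|)$ over $\Gamma_1$ are $O(h^{-3}\La^2)$. So every term supported there is $O(e^{-1/h})$.

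On each time slice of $\Gamma_2$, \eqref{eq:force}, \eqref{eq:H1}, and \eqref{eq:tail} give
\[
\int|S|\les1,\qquad\int\rho\les(h\La)^{-2},\qquad\int\rho|\na V[\rho]|\les(h\La)^{-2/9}.
\]
Now $\beta\La^{-2/9}\le e^{-600L^2/h}$. Consequently,
\begin{equation}\label{eq:border}
\iint_{\Gamma_2}\Big(\beta\La^{-1}|S|+L^3\beta\La\rho+\beta\rho|\na V[\rho]|\Big)\les e^{-1/h}.
\end{equation}

\emph{Step 2: the linear terms.} We have
\[
\na^2\alpha:S=\chi e^\psi S_{11}+O(\beta\La^{-1}|S|),
\]
where the error is supported in $\Gamma_2$. Also $S_{11}\ge4(\pa_1w)^2$. With $v=e^{\psi/2}w$, there is the identity
\begin{equation}\label{eq:hardy}
4e^\psi(\pa_1w)^2-\rho\,\pa_z^4a=4(\pa_1v)^2+\psi_{zz}v^2-2\pa_1(\psi_zv^2).
\end{equation}
We multiply it by $\chi$, discard the square, and integrate the last term by parts. Apart from the self-interaction, every term in which $\chi$ is differentiated or differs from one is then supported in $\Gamma_1\cup\Gamma_2$. By \eqref{eq:breg}, the coefficient of $\rho$ in these terms is $O(L^3\beta\La)$. Hence \eqref{eq:virial} and Step~1 yield
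\begin{equation}\label{eq:linear}
\iint_\Omega\PP\rho\le2\Big|\iint\rho\,\na\alpha\cdot\na V[\rho]\Big|+O(e^{-1/h}).
\end{equation}

\emph{Step 3: localization of the force.} Put $r=\sqrt d/L$. Let $\{\chi_\nu\}_{\nu\in\Z^d}$ be a smooth nonnegative partition of unity at scale $1/L$, with $\chi_\nu$ supported in the closed ball of radius $r$ about $y_\nu=\nu/L$. Let $\zeta_\nu$ be a cutoff as in Lemma~\ref{lem:morawetz}, equal to one on $B(y_\nu,2r)$ and supported in $B_\nu=B(y_\nu,3r)$. We decompose the force term in \eqref{eq:linear} according to $\chi_\nu$ and the intervals $I=[n,n+1]$.

The pieces for which $I^*\times B(y_\nu,1)\not\subset\Omega$ live in $\Gamma_1\cup\Gamma_2$. Since $|\na\alpha|\les\beta$, their sum is $O(e^{-1/h})$ by Step~1.

In each of the other pieces, $\na\alpha=be_1$. By \eqref{eq:breg}, each of the functions $b$ and $\omega$ is comparable to a constant on $I^*\times B_\nu$. We claim that
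\begin{equation}\label{eq:piece}
\int_I\Big|\int\chi_\nu b\rho\,\pa_1V[\rho]\,dy\Big|ds\les L^{7/4}\int_{I^*}\int_{B_\nu}\omega b\rho\,dy\,ds.
\end{equation}
The sets $I^*\times B_\nu$ have bounded overlap, so \eqref{eq:piece} and \eqref{eq:linear} imply the lemma. To prove \eqref{eq:piece}, we split $V[\rho]=V[\zeta_\nu^2\rho]+V[(1-\zeta_\nu^2)\rho]$.

\emph{Step 4: the near field.} The vector field $Y=\chi_\nu be_1$ satisfies
\[
\norm{\na Y}_{L^\infty}+r^2\norm{\na^3Y}_{L^\infty}\les L\sup_{I\times B_\nu}b,
\]
and $\rho=\zeta_\nu^2\rho$ on its support. By Lemmas~\ref{lem:comm} and~\ref{lem:morawetz}, the contribution of $V[\zeta_\nu^2\rho]$ is at most a constant times
\[
L\sup_{I\times B_\nu}b\cdot L^{3/4}\sup_{s\in I}\mu(s,y_\nu)^{1/30}\int_{I^*}\int_{B_\nu}\rho.
\]
Lemma~\ref{lem:ball} bounds this by the right-hand side of \eqref{eq:piece}.

\emph{Step 5: the far field.} For $y$ in the support of $\chi_\nu$,
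\[
|\na V[(1-\zeta_\nu^2)\rho](y)|\les\int_{|y-y'|\ge r}\frac{\rho(y')}{|y-y'|^3}\,dy'.
\]
On $|y-y'|\le1$, we apply H\"older's inequality with the kernel in $L^{3d/4}$. By \eqref{eq:force} and Lemma~\ref{lem:ball}, this range contributes at most a constant times
\[
r^{-5/3}\norm w_{L^{q_{2/3}}(B(y,1))}^2\les L^{5/3}\mu(s,y)^{1/9}\les L^{5/3}\omega(z).
\]
For the remaining range, let $R=\min\{1+z_+/2,\,1/h\}$. We cover $B(y,R)$ by $O(R^d)$ unit balls centered in it, and use \eqref{eq:ball} on each of them. Outside $B(y,R)$ we use only the total mass. The contribution is at most a constant times
\[
R^d(e^{-z_+/2}+h^N)^{2/3}+R^{-3}\les\jp{z_+}^de^{-z_+/3}+h^{2N/3-d}+\jp{z_+}^{-3}+h^3\les\omega(z).
\]
This proves \eqref{eq:piece}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tunnel}]
Since $7/4<2$, Lemmas~\ref{lem:positive} and~\ref{lem:virial} give, for large $L$,
\begin{equation}\label{eq:absorb}
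\iint_\Omega\omega b\rho\les\iint_{\Omega\cap\{z\le-2\}}|z|\,b\rho+e^{-1/h}.
\end{equation}
For $0\le s\le1$ and $0\le z\le1$, we have $\omega\ge1/2$ and $b\ge e^\psi/(5L)\gtrsim1/L$. The left-hand side of \eqref{eq:absorb} is therefore $\gtrsim m_*/L$.

For $z\le0$, we have $\phi(z)\le Lz$, and so $b\le L^{-1}e^{Lz}\jp s^{-2}$ by \eqref{eq:b}. Let $l\ge2$ be an integer. By \eqref{eq:envelope} and $m_*>h^N$, the integral of $\rho$ over
\[
\Omega\cap\{n\le s\le n+1,\ -l-1\le z\le-l\}
\]
is $O(e^lm_*)$. Summing over $n$ and $l$, we arrive at
\[
\frac{m_*}L\les\frac{m_*}L\sum_{l\ge2}l\,e^{-(L-1)l}+e^{-1/h}\les e^{-L}\frac{m_*}L+e^{-1/h}.
\]
We now fix $L$ large enough to absorb the first term on the right. Then $h^N<m_*\les Le^{-1/h}$, which is false for small $h$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:fluid}, Theorem~\ref{thm:main}, and Corollary~\ref{cor:main}}
We first find a time window on which the lens transform of the fluid is trapped.

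\begin{proof}[Proof of Theorem~\ref{thm:fluid}]
Translate so that $x_0=0$. Let $M_0=8+\sqrt M$, and let $C_0,h_0$ be given by Proposition~\ref{prop:tunnel}. The hypotheses remain true when $K$ is increased. After adjusting $C$, we may thus assume that $h=1/K$ is small in terms of $d,\sigma,M$. Set
\[
\La=e^{C_0/h},\qquad\la(t)=\sqrt{h(T-t)}.
\]
It suffices to derive a contradiction from
\begin{equation}\label{eq:long}
\log\frac{T-t_0}{T-t_1}\ge4h^{-N}\La^2.
\end{equation}

Let $\zeta$ be Lipschitz and compactly supported. The continuity equation gives
\[
\Big|\frac d{dt}\norm{\zeta w}_{L^2}\Big|\le\norm{\na\zeta}_{L^\infty}\norm p_{L^2}\le2\norm{\na\zeta}_{L^\infty}\sqrt{\frac K{T-t}}.
\]
Integrating from $t$ to $t_1$, we get
\begin{equation}\label{eq:transport}
\big|\norm{\zeta w(t)}_{L^2}-\norm{\zeta w(t_1)}_{L^2}\big|\le4\norm{\na\zeta}_{L^\infty}\la(t)/h.
\end{equation}

By \eqref{eq:long}, the range of $\log\la$ on $[t_0,t_1]$ contains at least $\La^2$ disjoint open intervals of length $h^{-N}$. One of them, say $(\tau,\tau+h^{-N})$, satisfies
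\begin{equation}\label{eq:gap}
\int_{\tau\le\log|x|\le\tau+h^{-N}}\rho(t_1,x)\,dx\le M\La^{-2}.
\end{equation}
We restrict to the times at which $\tau\le\log\la\le\tau+2h^{1-N}$. In the variable $s$ of Lemma~\ref{lem:lens}, they form an interval of length $4h^{-N}$, which we center at $s=0$. We show that the lens transform $(\tilde w,\tilde p)$ is trapped.

Since $\la^2G\le1$, the bound \eqref{eq:H1} holds. For $R\le1/h$, the bound \eqref{eq:tail} follows from the conservation of mass. For $1/h\le R\le\La$, we use \eqref{eq:transport} with a cutoff $0\le\zeta\le1$ such that
\[
\zeta=1\text{ on }\{R\la\le|x|\le4\La\la\},\qquad
\operatorname{supp}\zeta\subset\{\tfrac12R\la\le|x|\le5\La\la\},\qquad|\na\zeta|\le\frac2{R\la}.
\]
Its support lies in the annulus of \eqref{eq:gap}, because $R\ge2$ and $2h^{1-N}+\log(5\La)\le h^{-N}$. Hence
\[
\norm{\tilde w(s)}_{L^2(R\le|y|\le4\La)}\le\frac8{hR}+\frac{\sqrt M}\La\le\frac{M_0}{hR}.
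\]
Thus $(\tilde w,\tilde p)$ is trapped, and it satisfies \eqref{eq:empty}.

On the other hand, take $0\le\zeta\le1$ equal to one on $\{|x|\le\la/h\}$ and vanishing for $|x|\ge\la/h^2$, with $|\na\zeta|\le2h^2/\la$. Since $\la/h=\sqrt{K(T-t)}$, \eqref{eq:conc} and \eqref{eq:transport} give
\[
\norm{\tilde w(s)}_{L^2(|y|\le h^{-2})}\ge h^{1/2}-8h\ge\tfrac12h^{1/2}
\]
for all $s$ in the window. This contradicts \eqref{eq:empty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:madelung}, $u$ defines a solution of (Q$_0$), and $G$ is comparable to $\norm{\na u}_{L^2}^2$. By \eqref{eq:scaling},
\begin{equation}\label{eq:Glow}
(T-t)G(t)\ge c_0
\end{equation}
for some $c_0=c_0(d,\sigma,M)>0$. Choose $t_*$ so that $G\ge4|E|$ on $[t_*,T)$.

We first verify \eqref{eq:conc} by a standard concentration argument. Let $t_1\ge t_*$. At this time $\int\rho V[\rho]=2G-4E\ge G$. Define
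\[
v(y)=G(t_1)^{-d/4}\,w\big(t_1,G(t_1)^{-1/2}y\big),\qquad q=q_{1/2}.
\]
Then $\norm v_{H^1}\les1$, and $\norm v_{L^q}\gtrsim1$ by \eqref{eq:GN}. Let $Q$ run over the cubes of the unit lattice. The Sobolev and Gagliardo--Nirenberg inequalities on each cube give
\[
1\les\sum_Q\norm v_{L^q(Q)}^q\les\sup_Q\norm v_{L^q(Q)}^{q-2}\sum_Q\norm v_{H^1(Q)}^2\les\sup_Q\norm v_{L^2(Q)}^{(q-2)/2}.
\]
By \eqref{eq:Glow}, some ball of radius $\sqrt{d(T-t_1)/c_0}$ therefore carries mass at least $c_1$ at time $t_1$, where $c_1=c_1(d,\sigma,M)>0$.

Now let $t_*\le t_0<t_1$, and set
\[
K=C_1\sup_{t_0\le t\le t_1}(T-t)G(t),\qquad C_1=\max\Big\{1,\frac1{c_0},\frac d{c_0^2},\frac1{c_0c_1}\Big\}.
\]
By \eqref{eq:Glow}, we have $K\ge\max\{1,d/c_0,1/c_1\}$. So all hypotheses of Theorem~\ref{thm:fluid} hold, and
\[
\log\log\frac{T-t_0}{T-t_1}\le CK.
\]
This is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
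Fix $t_0=t_*$ and let $t_1\to T$. Let $t\in[t_0,t_1]$ attain the maximum in \eqref{eq:main}. The maximum tends to infinity, so $t\to T$. Since $t\le t_1$,
\[
(T-t)\norm{\na u(t)}_{L^2}^2\ge c\log\log\frac{T-t_0}{T-t}=(c+o(1))\log|\log(T-t)|.\qedhere
\]
\end{proof}

\end{document}
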